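\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\sA}{\mathscr A}
\newcommand{\sB}{\mathscr B}
\newcommand{\sC}{\mathscr C}
\newcommand{\sE}{\mathscr E}
\DeclareMathOperator{\Cov}{Cov}

\title{\bf Uniform isoperimetry and cluster repulsion\\ in supercritical percolation}
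\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every transitive graph, throughout the supercritical phase, the infinite clusters of Bernoulli bond percolation contain an invariant random subgraph with the same isoperimetric profile as the ambient graph up to a constant factor $\delta$. The inequality holds for all finite sets, with no anchor, and the subgraph omits only an $O(e^{-c/\delta})$ proportion of the infinite clusters. This answers a question of Hutchcroft. The proof rests on a \emph{repulsion inequality for arbitrarily many clusters}, which also yields Pete's exponential cluster repulsion conjecture and the analyticity of the percolation probability on $(p_c,1)$ for every transitive graph.
\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G=(V,E)$ be an infinite, connected, locally finite graph that is \textbf{transitive}, so that its automorphism group has a single orbit on $V$. \textbf{Bernoulli bond percolation} is the random subgraph $G_p$ in which each edge is \textbf{open} with probability $p$ and \textbf{closed} otherwise, independently of the other edges. The components of the open subgraph are the \textbf{clusters}. We fix a vertex $o$, write $K$ for its cluster and $K_\infty$ for the union of the infinite clusters, and set
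\[
\theta(p)=\P_p(o\in K_\infty),\qquad p_c=\inf\{p:\theta(p)>0\}.
\]

Benjamini, Lyons, and Schramm \cite{BLS} began the study of how much of the geometry of $G$ is inherited by the infinite clusters when $p>p_c$. This paper concerns isoperimetry. Let $\partial W$ be the set of edges with exactly one endpoint in $W$, and define
\[
\kappa(W)=\min\{|\partial A|:W\subseteq A,\ A\text{ finite}\},\qquad
\Phi(n)=\min\{|\partial A|:n\le |A|<\infty\},
\]
with $\kappa(W)=\infty$ when $W$ is infinite. The function $\kappa$ is increasing and subadditive, and by Menger's theorem it counts edge-disjoint paths from $W$ to infinity. A bounded degree graph satisfies a \textbf{uniform $d$-dimensional isoperimetric inequality} if $\Phi(n)\ge cn^{(d-1)/d}$ for some $c>0$. Infinite clusters contain arbitrarily long dangling paths when $p<1$, so they satisfy no such inequality with $d>1$. The usual remedy is to ask for an \textbf{anchored} inequality, which concerns only the connected sets containing a given vertex and allows the constant to depend on that vertex.

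Hutchcroft \cite[Theorem 1.1]{H} proved that the anchored isoperimetric dimension of supercritical clusters is characterised by the tail of the volume of finite clusters, and by two related estimates. The anchored theory has since been completed. Diskin, Easo, Radhakrishnan, Sudakov, and Tassion \cite{DERST} proved the sharp tail bound on every transitive graph, and Diskin, Lichev, Radhakrishnan, Sudakov, and Verhoeven \cite{DLRSV} proved that the anchored profile of an infinite cluster is at least a constant multiple of $\Phi$.

Hutchcroft also asked \cite[Question 4.2]{H} whether the anchor can be dropped by passing to a subgraph of positive density, on $\Z^d$ or on other transitive graphs. He showed by an example that this does not follow from an anchored inequality. Our main theorem answers the question for every transitive graph and every supercritical parameter.

\begin{theorem}[Uniform isoperimetry]\label{thm:main}
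Let $G$ be an infinite, connected, locally finite, transitive graph and let $p_c<p<1$. There exist positive constants $c$ and $C$ such that for each $0<\delta\le c$ there is a random set $U\subseteq K_\infty$, whose joint law with $G_p$ is automorphism-invariant, with the following properties.
\begin{enumerate}[label=\emph{(\roman*)}]
\item Almost surely, every finite non-empty set $W\subseteq U$ is joined to $U\setminus W$ by at least
$\delta\kappa(W)\ge\delta\Phi(|W|)$ open edges.
\item Let $K'$ be the component of $o$ in the subgraph of $G_p$ induced by $K_\infty\setminus U$, with $K'=\emptyset$ if $o\notin K_\infty\setminus U$. Then
\[
\P\bigl(\kappa(K')\ge n\bigr)\le C\exp\bigl[-c\max\{n,1/\delta\}\bigr]
\]
for every $n\ge1$. In particular, $\P(o\in U)\ge\theta(p)-Ce^{-c/\delta}$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) says that each finite subset of $U$ has, up to the factor $\delta$, as many edge-disjoint open paths to infinity inside $U$ as it has edge-disjoint paths to infinity in $G$. The dependence on $\delta$ in (ii) is optimal already on $\Z^d$. Indeed, with probability at least $e^{-O(k)}$ the origin is the tip of a straight path of $k$ vertices dangling from $K_\infty$, and (i) then forces $o\notin U$ if $k>1/\delta$.
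\end{remark}

The first condition of \cite[Theorem 1.1]{H} forces $G$ to have uniform isoperimetric dimension at least $d$, since $\P_p(S\nleftrightarrow\infty)\ge(1-p)^{|\partial S|}$. The following corollary therefore strengthens the anchored conclusion of that theorem to a uniform one, with no loss in the exponent.

\begin{corollary}
Suppose that the transitive graph $G$ satisfies a uniform $d$-dimensional isoperimetric inequality, and let $p_c<p<1$ and $\eps>0$. Then $G_p$ has an invariant random subgraph of density at least $\theta(p)-\eps$ that meets every infinite cluster and satisfies a uniform $d$-dimensional isoperimetric inequality with a deterministic constant.
\end{corollary}

For nonamenable graphs, the existence of a positive density subgraph with positive Cheeger constant follows from \cite{BLS,Virag,HH}. We know of no earlier answer to Hutchcroft's question for an amenable graph.

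The estimate behind Theorem \ref{thm:main} has two further consequences. Write $\tau(A,B)$ for the number of edges between $A$ and $B$. Pete \cite{Pete} proved that $\tau(K,K_\infty)$ has an exponential tail on the event $|K|<\infty$ when $G=\Z^d$, and conjectured the same for transitive graphs \cite[Conjecture 12.32]{PGG}. The conjecture was known for nonamenable graphs \cite{HH} and for graphs of polynomial growth \cite{MP}, and a version with sprinkling appears in \cite[Proposition 2.1]{H}. The general case is recorded as open in \cite[Section 2]{DLRSV}.

\begin{theorem}[Exponential cluster repulsion]\label{thm:repulsion}
For $G$ and $p$ as in Theorem \ref{thm:main}, there exist positive constants $c$ and $C$ such that
\[
\P_p\bigl(n\le|K|<\infty\text{ and }\tau(K,K_\infty)\ge t\bigr)\le C\exp\bigl[-c\max\{\Phi(n),t\}\bigr]
\]
for every $n\ge1$ and $t\ge0$.
\end{theorem}

The next result was likewise known for $\Z^d$ \cite{GP}, for nonamenable graphs \cite{HH}, and for graphs of polynomial growth \cite{MP}.

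\begin{theorem}\label{thm:analytic}
For $G$ as in Theorem \ref{thm:main}, the function $\theta$ is real analytic on $(p_c,1)$.
\end{theorem}

Our main input is supercritical sharpness, in the following form.

\begin{theorem}[{\cite[Theorem 2]{DERST}}]\label{thm:DERST}
For each $p>p_c$ there exists $c>0$ such that
$\P_p(S\nleftrightarrow\infty,\ \kappa(K_S)\ge n)\le e^{-cn}$
for every finite $S\subseteq V$ and $n\ge1$, where $K_S$ is the union of the clusters meeting $S$.
\end{theorem}

\noindent\textbf{About the proof.}
We obtain $U$ by repeatedly deleting sets that violate (i), as in the nonamenable case \cite{BLS,Virag}. Each deletion can create new violations, so a bound on the probability of one bad set does not suffice. We need to show that a whole family of adjacent bad sets $W_i$ has probability exponentially small in $\sum_i\kappa(W_i)$, which can be much larger than $\kappa(\bigcup_iW_i)$. Section \ref{sec:repulsion} proves an inequality of this kind.

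The main case is that of amenable graphs of superpolynomial growth, where no renormalisation is available. There we partition $G$ into cells grown around the large clusters of $G_{p_1}$ for some $p_1<p$. Unions of cells have very little entropy, so a Peierls argument in the sprinkled edges succeeds unless a cutset runs almost entirely far from the large clusters. We exclude this by enclosing such a cutset in one of a few containers and bounding the probability for each container by a Hamming distance estimate. Section \ref{sec:iso} converts the inequality into a bound on families of bad sets, and Section \ref{sec:main} constructs $U$.

\section{A repulsion inequality for many clusters}\label{sec:repulsion}

Let $\Delta$ be the degree of $G$. We write $B_r(W)$ for the $r$-neighbourhood of $W$, put $B_r=B_r(o)$, and write $V(F)$ for the set of endpoints of a set of edges $F$. An edge \textbf{touches} a set if it has an endpoint in it. Configurations $\omega$ are identified with their sets of open edges.

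The \textbf{colour} $\sigma(v)$ of a vertex is its cluster in $\omega$ if that cluster is finite, and is the symbol $\infty$ otherwise. For finite $F\subseteq E$, let $\Gamma(\omega,F)$ be the multigraph on the set of colours with an edge from $\sigma(u)$ to $\sigma(v)$ for each $uv\in F$. We call $F$ \textbf{admissible} for $\omega$ if $K$ is finite and every edge of $F$ lies on a simple path from $K$ to $\infty$ in $\Gamma(\omega,F)$. The edges of an admissible set are necessarily closed. The \textbf{pieces} of $F$ are the finite clusters meeting $V(F)\cup\{o\}$, and $\kappa_F$ denotes the sum of $\kappa(W)$ over the pieces $W$.

\begin{prop}\label{prop:main}
For each $p_c<p<1$ there exists $0<x<1$ such that
\begin{equation}\label{eq:main}
\E_p\sum_{F\text{ admissible}}x^{|F|}e^{x\kappa_F}<\infty.
\end{equation}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:repulsion} given Proposition \ref{prop:main}]
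When $K$ is finite, every set $F$ of edges between $K$ and $K_\infty$ is admissible and has $\kappa_F=\kappa(K)\ge\Phi(|K|)$. Thus $(1+x)^{\tau(K,K_\infty)}e^{x\Phi(|K|)}$ is integrable on $\{|K|<\infty\}$, and Markov's inequality applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:analytic} given Proposition \ref{prop:main}]
Fix $p_c<p<1$. For finite $\Lambda\subseteq E$, let $\theta_\Lambda(q)$ be the probability that $o\leftrightarrow\infty$ when the edges of $\Lambda$ have parameter $q$ and the others have parameter $p$. By multilinearity,
\[
\theta_\Lambda(q)=\sum_{F\subseteq\Lambda}(q-p)^{|F|}\,\E_p\nabla_F,\qquad
\nabla_F=\sum_{F'\subseteq F}(-1)^{|F\setminus F'|}\,\mathbf 1\bigl(o\leftrightarrow\infty\text{ in }(\omega\setminus F)\cup F'\bigr).
\]
If $F\ne\emptyset$ and $\nabla_F\ne0$ then each edge of $F$ is pivotal for some choice of $F'$, so $F$ is admissible for $\omega\setminus F$. Hence $|\E_p\nabla_F|\le(2/(1-p))^{|F|}\,\P_p(F\text{ admissible})$, and the sum over all finite $F$ converges absolutely when $|q-p|\le x(1-p)/2$.

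It remains to see that $\theta_\Lambda(q)\to\theta(q)$ as $\Lambda\uparrow E$. For $q\le p$ this holds because $\theta_\Lambda(q)$ lies between $\theta(q)$ and the $\P_q$-probability that an edge outside $\Lambda$ touches $K$. For $q>p$ it holds because, in the monotone coupling, every infinite cluster of $G_q$ almost surely contains an infinite cluster of $G_p$ \cite{Schonmann}.
\end{proof}

The proof of Proposition \ref{prop:main} has three cases, of which the first is quick.

\begin{proof}[Proof of Proposition \ref{prop:main} for nonamenable graphs]
Given an admissible $F$, open those of its edges that join two pieces. The union of the pieces becomes the cluster of $o$. If this cluster has $n$ vertices then $\kappa_F\le\Delta n$, and $F$ is a subset of the at most $\Delta n$ edges touching it. The left side of \eqref{eq:main} is therefore at most
$\sum_n\P_p(|K|=n)(1+x/p)^{\Delta n}e^{x\Delta n}$.
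Since $\Phi(n)\ge cn$, Theorem \ref{thm:DERST} makes this finite for small $x$.
\end{proof}

For the other cases we use standard consequences of \cite{Gromov,Trofimov,CSC}, recalled in \cite[Section 1]{H}. Either $|B_r|\asymp r^d$ and $\Phi(n)\ge cn^{(d-1)/d}$ for some integer $d$, where $d\ge2$ since $p_c<1$, or else $G$ has \textbf{superpolynomial growth}. In the latter case $|B_r|/r^d\to\infty$ and $\Phi(n)/n^{(d-1)/d}\to\infty$ for every $d$.

\subsection{Counting cutsets}

For a finite set $X$, let $f(X)$ be the number of finite components of its complement, and let the \textbf{filling} $\overline X$ be the union of $X$ with these components. Note that $\partial\overline X\subseteq\partial X$. A finite connected set is \textbf{solid} if it equals its filling.

The idea of counting cutsets by sampling them at random was brought to this subject by Easo, Severo, and Tassion \cite{EST}. The next lemma is a variant of the argument based on Karger's contraction algorithm \cite{Karger} that Hartarsky, Severo, and Teixeira describe and extend in \cite{HST}, where it is credited to AI-generated work of 2026. We contract in parallel, and add marks to deal with sets that are not solid.

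\begin{lemma}\label{lem:count}
The following holds whenever $\lambda$ exceeds a universal constant. Let $Q$ be a connected, locally finite multigraph in which $|\partial X|\ge\lambda|X|^{1/2}$ for every finite set $X$. Then for every vertex $v$ and $0\le a<1$,
\begin{equation}\label{eq:count}
\sum_{X\ni v}(1-a)^{|X|}\,a^{f(X)}\,e^{-|\partial X|/\sqrt\lambda}\le\frac1\lambda,
\end{equation}
where the sum is over finite connected sets and $0^0=1$.
\end{lemma}

\begin{proof}
Mark each vertex independently with probability $a$, and start from the partition into singletons. Call a part \emph{active} if it is finite and contains no mark. In each round, every active part independently picks a uniform edge of its boundary, and parts are merged along all picked edges. An active part produced by a round is a union of at least two previously active parts. After $j$ rounds every active part therefore has at least $2^j$ vertices and at least $b_j=\lambda2^{j/2}$ boundary edges.

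Fix $X$. With probability at least $(1-a)^{|X|}a^{f(X)}$, there is no mark in $X$ and there is a mark in each finite component of its complement. Assume this, and suppose that after $j$ rounds no edge of $\partial X$ has been picked and $X$ is not yet a part. No active part is then a whole component of $Q\setminus\partial X$. So if an active part has $b$ boundary edges, of which $i$ lie in $\partial X$, then $i\le b-1$. By concavity of the logarithm, its pick avoids $\partial X$ with probability
\[
1-\frac ib\ge\exp\Bigl[-\frac{i\log b}{b-1}\Bigr]\ge\exp\Bigl[-\frac{i\log b_j}{b_j-1}\Bigr].
\]
The numbers $i$ sum to at most $2|\partial X|$, and $\sum_j(\log b_j)/(b_j-1)\le1/(4\sqrt\lambda)$ for large $\lambda$. If $\partial X$ keeps being avoided then $X$ becomes a part within $\log_2|X|$ rounds. Thus $X$ is an active part at some time with probability at least $(1-a)^{|X|}a^{f(X)}e^{-|\partial X|/(2\sqrt\lambda)}$. Only one part contains $v$ at each time, so the sum in \eqref{eq:count} is at most $\sum_je^{-b_j/(2\sqrt\lambda)}\le1/\lambda$.
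\end{proof}

We apply the lemma to quotients of $G$ by partitions into finite connected \textbf{cells}, together with an elementary principle. If a procedure makes at most $m$ successive choices, and the weights of the options at each choice sum to at most $b\ge1$, then the products of the weights along its possible runs sum to at most $b^m$.

\subsection{Certificates}

We next attach to each admissible set a structure that can be explored from $o$. It plays a similar role to the separating components of \cite{GP}.

An \textbf{object} is an edge $e$, a solid set $X$ called a \textbf{block}, or a finite connected set $T$ called a \textbf{strand}. The \textbf{support} of the object is $V(\{e\})$, $V(\partial X)$, or $T$ respectively. A vertex $v$ \textbf{triggers} an edge or strand if it belongs to it, and triggers a block $X$ if $v\in B_1(X)$. A \textbf{certificate} $\cC=(F,\cB,\cT)$ consists of finite sets of edges, blocks, and disjoint strands that can be ordered so that each object is triggered by $o$ or by a vertex in the support of an earlier object. We write $S$ for the union of $\{o\}$ with all the supports, and put $\Pi=\bigcup_{X\in\cB}\partial X$.

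The set $S$ is \textbf{linked}, meaning that it can be built from $\{o\}$ by finitely many moves of two kinds: adding a neighbour of a vertex already present, or adding $V(\partial X)$ for a solid set $X$ such that $B_1(X)$ contains a vertex already present.

Fix a configuration $\omega$ and an admissible set $F$. Let $\rho$ be any map from $V$ to the set of colours such that $\rho^{-1}(W)$ is finite for each finite cluster $W$. We think of $\rho$ as a coarse approximation to $\sigma$. The components of the level sets of $\rho$ are \textbf{territories}, and edges between distinct territories are \textbf{interface edges}. A vertex $v$ is \textbf{foreign} if $\sigma(v)\ne\rho(v)$ and $\sigma(v)$ is either $\infty$ or a piece of $F$.

\begin{lemma}\label{lem:certificate}
For each $D\ge0$ there is a certificate $(F,\cB,\cT)$ with the following properties.
\begin{enumerate}[label=\emph{(\alph*)}]
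\item Each block is the filling of a finite territory, $\Pi$ consists of interface edges, and $\sum_{X\in\cB}|\partial X|\le\Delta|S|$.
\item Each strand consists of foreign vertices and is a cluster of $\omega\setminus\Pi$.
\item At most $|\cB|+|F|$ strands have $D$ or fewer vertices.
\item $\kappa_F\le\Delta(D+2)|S|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y$ and $Y'$ be distinct territories with $Y$ finite. Then
\begin{equation}\label{eq:nested}
Y'\cap\overline Y\ne\emptyset\quad\Longrightarrow\quad Y'\text{ is finite and }Y\cap\overline{Y'}=\emptyset.
\end{equation}
Indeed, $Y'$ lies in a finite component of $V\setminus Y$, while the union of $Y$ with an infinite component of $V\setminus Y$ is connected and avoids $Y'$. In particular, distinct finite territories have distinct fillings. Of two adjacent territories at least one is finite, so \eqref{eq:nested} also shows that each interface edge lies in $\partial\overline Y$ for some finite territory $Y$. It does so for at most two such $Y$, since $\partial\overline Y\subseteq\partial Y$.

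We use only the following objects. The edges are those of $F$, and the blocks are the fillings of finite territories, so that (a) is automatic. The strands are those clusters of $\omega\setminus\{\text{interface edges}\}$ that consist of foreign vertices. On a strand, $\sigma$ and $\rho$ take distinct constant values, at most one of which is $\infty$, so strands are finite. Let $S^*$ be the smallest set that contains $o$ and the support of every object triggered by one of its vertices. Call these objects \emph{reached}. We use the following observation.

\begin{quote}
$(*)$ Let $u\in S^*$ and $u'\notin S^*$ be joined by an edge of $\omega\cup F$, and suppose that $\sigma(u')$ is $\infty$ or a piece. Then $\rho(u')=\sigma(u')$. If the territory $Y$ of $u'$ is finite then $\overline Y$ is reached, and every path from $u'$ that avoids $S^*$ stays in $\overline Y$.
\end{quote}
To see this, note that $uu'$ is neither an edge of $F$ nor an interface edge, since otherwise $u$ would trigger an object with $u'$ in its support. If $u'$ were foreign it would thus lie in a strand containing $u$, which is impossible for the same reason. Finally, $u$ triggers $\overline Y$, so that $V(\partial\overline Y)\subseteq S^*$.

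\smallskip\noindent\emph{Every edge $e\in F$ is reached.}
By admissibility there is a simple path in $\omega\cup F$ from $o$ to infinity through $e$ on which no colour occurs both before and after $e$. All the colours before $e$ are pieces. Suppose that neither endpoint of $e$ is in $S^*$, and let $\gamma$ be the maximal segment of the path that contains $e$ and avoids $S^*$. By $(*)$, the first vertex $u'$ of $\gamma$ lies in a territory $Y$ of colour $\sigma(u')$. This territory is finite and $\gamma\subseteq\overline Y$. Thus $\gamma$ has a last vertex $u''$, and by $(*)$ its territory $Y'$ has colour $\sigma(u'')\ne\sigma(u')$. By \eqref{eq:nested}, $Y'$ is finite and $u'\notin\overline{Y'}$. This contradicts $(*)$ applied to the reversal of $\gamma$.

\smallskip\noindent\emph{Each piece $W$ is covered by the reached strands inside $W$ and the reached fillings of territories of colour $W$.}
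By the previous step, $W$ meets $S^*$. A vertex of $W\cap S^*$ triggers its strand if it is foreign, and otherwise triggers the filling of its territory. For $v\in W\setminus S^*$, apply $(*)$ at the last exit from $S^*$ of an open path from $W\cap S^*$ to $v$.

\smallskip\noindent\emph{Choice of the certificate.}
Call the following finitely many reached objects \emph{required}: the edges of $F$, the blocks in the above covers, the strands in these covers with more than $D$ vertices, and the blocks whose boundaries touch some strand in these covers. Give each reached object a predecessor on a shortest chain of triggers leading to it from $o$. Select the required objects and all their ancestors. Then add every block whose boundary touches a selected strand.

The result is a certificate in which $\Pi$ contains every interface edge touching a strand, which gives (b). A selected strand with at most $D$ vertices is the predecessor of some selected object. That object is an edge or a block because strands are disjoint, and (c) follows.

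Each strand in the covers meets $S$. Indeed, either it is a whole piece, or an open interface edge leaves it and lies in the boundary of a required block. These strands therefore have at most $(D+1)|S|$ vertices in total. By subadditivity, $\kappa_F\le\sum_{X\in\cB}|\partial X|+\Delta(D+1)|S|$, which gives (d).
\end{proof}

\subsection{Graphs of polynomial growth}

Here we can use renormalisation, as in \cite{Pete,MP}. Suppose that $|B_r|\asymp r^d$ with $d\ge2$. Call $v$ \textbf{good} if an open path joins $B_{n/10}(v)$ to $\partial B_n(v)$ and at most one cluster of the configuration restricted to $B_{n/2}(v)$ meets both $B_{n/5}(v)$ and $\partial B_{n/2}(v)$. Otherwise call $v$ \textbf{bad}. Contreras, Martineau, and Tassion \cite[Proposition 1.3]{CMT} proved that if $p>p_c$ then $\P_p(v\text{ is bad})\le e^{-\sqrt n}$ for all large $n$.

We also use that there is a constant $n_0$ such that, for every solid $X$, the set $V(\partial X)$ is connected by steps of length at most $n_0$. This follows from \cite[Theorem 5.1]{Timar}, since $G$ is one-ended and its cycle space is generated by cycles of bounded length; see the proof of \cite[Lemma 2.1]{CMT}.

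\begin{proof}[Proof of Proposition \ref{prop:main} for graphs of polynomial growth]
Let $n\ge n_0$ be large. The constants $C_i$ and the implicit constants below do not depend on $n$. Take a maximal set of vertices that contains $o$ and has pairwise distances greater than $n$, and join two of these \emph{net points} if they are within distance $3n$. The resulting graph has degrees $O(1)$. For a linked set $S$, let $S'$ be the set of net points within distance $n$ of $S$.

We claim that there are at most $C_0^k$ possible sets $S'$ of size $k$. Consider a component of $S'$ that has $j$ points and does not contain $o$. In the construction of $S$, this component is first met when a set $V(\partial X)$ is added, with $B_1(X)$ containing an earlier vertex $v$. All net points within distance $n$ of $V(\partial X)$ lie in the component, so $V(\partial X)$ has diameter at most $3nj$. Both halves of a bi-infinite geodesic through $v$ meet $V(\partial X)$, so $v$ is within distance $3nj$ of this set. The component can thus be joined to an earlier one using $O(j)$ net points. Hence $S'$ lies in a connected set of $O(k)$ net points containing $o$, which proves the claim.

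For good $v$, let $\rho(v)$ be the colour of the unique cluster crossing from $B_{n/5}(v)$ to $\partial B_{n/2}(v)$. For bad $v$, let $\rho(v)=\sigma(v)$. Adjacent good vertices have the same value of $\rho$, and the cluster of a foreign vertex $v$ is a piece contained in $B_{n/2}(v)$. Apply Lemma \ref{lem:certificate} with $D=0$. Each vertex of $S$ is within distance $1$ of a bad vertex or within distance $n$ of $V(F)\cup\{o\}$. So all but $C_1(|F|+1)$ points of $S'$ are \emph{spoiled}, meaning that they are within distance $n+1$ of a bad vertex.

Net points at distance more than $5n$ are spoiled independently. The probability that at least half of $k$ given net points are spoiled is therefore at most $2^k(|B_{n+1}|e^{-\sqrt n})^{k/C_2}$, and we fix $n$ so that this is at most $(8C_0)^{-k}$. If fewer than half of the $k$ points of $S'$ are spoiled then $|F|\ge k/(2C_1)-1$.

Given $S'$, the set $F$ is contained in a fixed set of at most $\Delta|B_n|k$ edges, and $\kappa_F\le2\Delta|B_n|k$. For small $x$, the sum of $x^{|F|/2}e^{x\kappa_F}$ over the sets $F$ giving rise to $S'$ is thus at most $2^k$. The left side of \eqref{eq:main} is at most
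\[
\sum_{k\ge1}(2C_0)^k\Bigl[(8C_0)^{-k}+x^{k/(4C_1)-1/2}\Bigr],
\]
which is finite for small $x$.
\end{proof}

\subsection{Linked sets pass near large clusters}

For the rest of Section \ref{sec:repulsion}, $G$ is amenable and has superpolynomial growth. In particular it is unimodular \cite{SW}, so the mass-transport principle holds \cite[Chapter 8]{LP}. Fix $p_c<p_0<p_1<p$. For a large integer $R$, set
\[
\eta=\frac{p-p_1}{1-p_1},\qquad\beta=\frac{\eta}{16\Delta},\qquad h=\beta^{5R},\qquad M=\lceil h^{-20}\rceil,\qquad r=\lfloor R/2\rfloor.
\]
All statements below are for sufficiently large $R$. The constants $c$ and $C$ may change from line to line but do not depend on $R$, while $C_R$ may. Given a configuration, let $L$ be the union of its clusters with at least $M$ vertices, and let $Z=V\setminus B_R(L)$.

\begin{prop}\label{prop:vacant}
For every $N\ge1$,
\[
\P_{p_1}\bigl(\text{there is a linked set $S$ with $|S|=N$ and $|S\setminus Z|\le h^2N$}\bigr)\le C_R\,e^{-h^2N}.
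\]
\end{prop}

A set can be kept away from $L$ by closing a cutset around it and breaking up the interior into small clusters. We measure the cost of doing this by
\[
J(W)=\min\{|\partial A|+h|A|:W\subseteq A,\ A\text{ finite}\}.
\]
This function is increasing and subadditive, and $h|W|\le J(W)\le(\Delta+1)|W|$.

\begin{lemma}\label{lem:container}
If $A$ is finite and $t\ge h^2|A|$ then $\P_{p_1}\bigl(J(B_r(Z\cap A))\ge t\bigr)\le\exp[-t/R^7]$.
\end{lemma}

\begin{proof}
The event $\sE$ in question is decreasing and depends on finitely many edges, and we may assume that it is non-empty. Let $H$ be the least number of edges that must be closed for $\sE$ to hold. We use the Hamming distance inequality of Grimmett and Piza \cite{GrPi}, which is also a main tool of \cite{CMT}:
\begin{equation}\label{eq:Hamming}
\P_{p_1}(\sE)\le\exp\bigl[-(p_1-p_0)\,\E_{p_0}H\bigr].
\end{equation}
To prove it, let $\xi$ count the open edges among those on which $\sE$ depends. Since $\xi-H$ is increasing, the Harris inequality gives
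$q(1-q)\frac{d}{dq}\P_q(\sE)=\Cov_q(\xi,\mathbf 1_\sE)\le\Cov_q(H,\mathbf 1_\sE)=-\P_q(\sE)\,\E_qH$.
As $\E_qH$ is increasing in $q$, integration yields \eqref{eq:Hamming}.

Let $\omega_0$ have law $\P_{p_0}$. Call a vertex $u$ \emph{sound} if its cluster is infinite and every $\omega_0$-connected set $Y\ni u$ with $|Y|<M$ has at least $\kappa(Y)/R^2$ open boundary edges. Inside an infinite cluster, this condition can fail only if $\kappa(Y)>R^2$. Closing the open boundary edges of $Y$ makes it a cluster. So Pete's union bound (see \cite[Appendix A]{CPP} and \cite[Section 3]{H}) and Theorem \ref{thm:DERST} give
\[
\P_{p_0}(u\in K_\infty,\ u\text{ not sound})\le\sum_{j>R^2}j\Bigl(\frac{\Delta M}{1-p_0}\Bigr)^{j/R^2}e^{-cj}\le e^{-cR^2},
\]
since $\log M\le CR$.

Let $\ell$ be minimal with $|B_\ell|\ge R^4$, so that $|B_\ell|\le CR^4$, $\kappa(B_\ell)\ge cR^2$, and $\ell\le r$. Call $v$ \emph{exceptional} if $B_\ell(v)$ contains no sound vertex. By the last display and Theorem \ref{thm:DERST} applied to $B_\ell(v)$, this has probability at most $e^{-cR^2}$.

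Now close $H$ edges of $\omega_0$ to obtain $\omega'\in\sE$, and let $Z'$ be the set $Z$ for $\omega'$. Each non-exceptional vertex of $B_r(Z'\cap A)$ is within distance $\ell$ of a sound vertex. That sound vertex is within distance $R$ of $Z'$, so its $\omega'$-cluster has fewer than $M$ vertices. Let $\mathcal Y$ be the set of $\omega'$-clusters obtained in this way. All of their $\omega_0$-open boundary edges were closed, so soundness gives $\sum_{Y\in\mathcal Y}\kappa(Y)\le2R^2H$.

For $Y\in\mathcal Y$, let $Y^*\supseteq Y$ attain $\kappa(Y)$. Then $|\partial Y^*|\le\Delta M$, and hence
\[
|Y^*|\le C|\partial Y^*|^{41/40}\le Ch^{-1/2}|\partial Y^*|.
\]
Thus $J(Y^*)\le2\kappa(Y)$. Since $|B_\ell(Y^*)\setminus Y^*|\le|B_\ell|\kappa(Y)$, we get $J(B_\ell(Y))\le CR^4\kappa(Y)$. By subadditivity,
\[
t\le J(B_r(Z'\cap A))\le CR^6H+(\Delta+1)\,\#\{\text{exceptional vertices in }B_r(A)\}.
\]
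The last term has expectation at most $(\Delta+1)|B_r|h^{-2}e^{-cR^2}t\le t/2$. So $\E_{p_0}H\ge ct/R^6$, and \eqref{eq:Hamming} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vacant}]
On the event in question, choose such a set $S$ as a function of the configuration. Let $A$ attain $J(B_r(S))$ and put $t=\lceil J(B_r(S))\rceil\ge hN$. Since $J(B_r(S\setminus Z))\le(\Delta+1)|B_r|h^2N\le hN/2$, we have
\begin{equation}\label{eq:cost}
J(B_r(S\cap Z))\ge\tfrac12J(B_r(S))\ge t/4.
\end{equation}
We will enclose $S$ in a set drawn from a small family and then apply Lemma \ref{lem:container}.

\smallskip\noindent\emph{Rounding.}
Independently of the percolation, take an automorphism-invariant maximal set of \emph{centres} with pairwise distances greater than $r$, for instance by the random greedy algorithm. Let $\pi(v)$ be the centre nearest to $v$, with ties broken by independent uniform labels on the centres. The fibres of $\pi$ are connected cells, each containing the ball of radius $\lfloor r/2\rfloor$ about its centre and contained in the ball of radius $r$. Since the growth is superpolynomial, the quotient graph satisfies the hypothesis of Lemma \ref{lem:count} with $\lambda=R^{20}$.

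The set $A'=\{v:\pi(v)\in A\}$ is a finite union of cells that contains $S$. Join each $v$ to $\pi(v)$ by a uniformly chosen geodesic. By mass transport, the expected number of these geodesics through a given vertex is at most $r+1$. The geodesic of a vertex in the symmetric difference $A\triangle A'$ crosses $\partial A$, so $|A\triangle A'|$ has conditional expectation at most $(r+1)|\partial A|$ given the percolation. With conditional probability at least $1/2$ we therefore have
\begin{equation}\label{eq:rounding}
|\partial A'|+h|A'|\le m:=CRt.
\end{equation}

\smallskip\noindent\emph{The container.}
We form a list of sets, beginning with the component of $A'$ containing $o$, and examine the boundary edges of each listed set in turn. If an edge leaving a listed component of $A'$ enters a finite component $Y$ of $V\setminus A'$, we list $\overline Y$. An edge leaving a listed filling enters a component of $A'$, which we list. Nothing is listed twice, so there are at most $2|\partial A'|$ examinations. Let $A''$ be the union of the listed components of $A'$.

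We show that $S\subseteq A''$ by induction on the moves that build $S$. Since $S\subseteq A'$, a vertex of $S$ adjacent to $A''$ belongs to $A''$. It therefore suffices to consider a solid set $X$ that meets $A''$ and has $V(\partial X)\subseteq A'$, and to show that each $y\in X\cap V(\partial X)$ lies in $A''$.

Suppose not, and take a path in $X$ from $A''$ to $y$ that has only its first vertex in $A''$. Its second vertex lies in a component $Y$ of $V\setminus A'$. This component cannot cross $\partial X$, so $Y\subseteq X$ and $\overline Y$ is listed. The vertex $y\in A'$ has a neighbour in an infinite component of $V\setminus X$, so $y\notin\overline Y$. The path must therefore leave $\overline Y$, and in doing so it returns to $A''$. This is a contradiction.

\smallskip\noindent\emph{Counting containers.}
Fix the partition and $t$. Give each listed set the weight appearing in \eqref{eq:count} for the quotient graph, taking $a=h/\lambda$ for components and $a=0$ for fillings. At each examination we either list nothing or list one set of a known type containing a known cell. The options have total weight at most $1+1/\lambda$, so the lists compatible with \eqref{eq:rounding} have total weight at most $e^{2m/\lambda}$.

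Each finite union of cells has at least $\lambda$ boundary edges, so $f(X)\le|\partial X|/\lambda$. Since $\log(1/a)\le CR$ when $a=h/\lambda$, each list compatible with \eqref{eq:rounding} has weight at least
\[
(1-a)^{m/h}\,a^{m/\lambda}\,e^{-2m/\sqrt\lambda}\ge e^{-3m/R^{10}}.
\]
Thus $A''$ belongs to a family of at most $e^{4m/R^{10}}\le e^{t/R^8}$ sets that depends only on $t$ and the partition. Each member of the family has $h^2|A''|\le hm\le t/4$, and \eqref{eq:cost} gives $J(B_r(Z\cap A''))\ge t/4$. By Lemma \ref{lem:container}, the probability in the proposition is at most
\[
2\sum_{t\ge hN}\exp\Bigl[\frac{t}{R^8}-\frac{t}{4R^7}\Bigr]\le C_R\,e^{-h^2N}.\qedhere
\]
\end{proof}

\subsection{Sprinkling}

We finish by sprinkling between nearby large clusters, in the spirit of Benjamini and Tassion \cite{BT}.

\begin{proof}[Proof of Proposition \ref{prop:main} for amenable graphs of superpolynomial growth]
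Let $\omega_1$ have law $\P_{p_1}$, and obtain $\omega$ by opening each of its closed edges independently with probability $\eta$. Then $\omega$ has law $\P_p$. Write $\bP$ for the conditional law given $\omega_1$, and define $L$ and $Z$ using $\omega_1$.

\smallskip\noindent\emph{Cells.}
Partition $L$ into finite $\omega_1$-connected \emph{cores} with at least $M$ vertices each. To do this, take a maximal family of disjoint $\omega_1$-connected sets of size $M$, and attach each remaining component in $L$ to one of them along an open edge. The \emph{depth} of a vertex is its distance to $L$. Give each $v\notin L$ a neighbour of smaller depth as its \emph{parent}. The cell of a core consists of the vertices whose ancestral lines end in that core.

Proposition \ref{prop:vacant} and transitivity imply that $Z$ almost surely contains no infinite path, so the cells are finite by K\"onig's lemma. As $M\ge h^{-20}$, the quotient graph satisfies the hypothesis of Lemma \ref{lem:count} with $\lambda=h^{-8}$. Put $\eps=\lambda^{-1/2}=h^4$. For an edge $e$ between two cells, let $\gamma_e$ be the path between their cores formed by $e$ and the ancestral lines of its endpoints.

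Let $\sC_N$ be the set of certificates with $|S|=N$ whose blocks are unions of cells, whose strands avoid $L$, and which satisfy
\[
\sum_{X\in\cB}|\partial X|\le\Delta N,\qquad|\cT|\le(\Delta+1)N/\lambda+|F|.
\]
This set depends only on $\omega_1$. For $\cC\in\sC_N$, let $\sA_\cC$ be the event that every strand is a cluster of $\omega\setminus\Pi$. Let $\sB_\cC$ be the event that no path $\gamma_e$ with $e\in\Pi$ is open in $\omega$.

Let $\rho(v)$ be the colour in $\omega$ of the core of the cell of $v$, and apply Lemma \ref{lem:certificate} with $D=\lambda$. Each block has at least $\lambda$ boundary edges, and no vertex of $L$ is foreign. Every admissible $F$ therefore extends to some $\cC\in\sC_N$ for which $\sA_\cC\cap\sB_\cC$ holds. Hence
\begin{equation}\label{eq:reduction}
\sum_{F\text{ admissible}}x^{|F|}e^{x\kappa_F}\le\sum_{N\ge1}e^{x\Delta(\lambda+2)N}\,\Sigma_N,\qquad\Sigma_N=\sum_{\cC\in\sC_N}x^{|F|}\,\mathbf 1(\sA_\cC\cap\sB_\cC).
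\end{equation}

\smallskip\noindent\emph{Entropy.}
We claim that for every configuration $\omega$,
\begin{equation}\label{eq:entropy}
\sum_{\cC\in\sC_N}\eps^{2|F|}\,\mathbf 1(\omega\in\sA_\cC)\le e^{C\eps N}.
\end{equation}
Consider a procedure that discovers vertices, starting with $o$, and flags some of them. Each discovered vertex is processed once, in an order set by a fixed rule that gives priority to flagged vertices. Processing $v$ has three steps.
\begin{enumerate}
\item Choose a set of edges at $v$ and a set of solid unions of cells meeting $B_1(v)$. Record them as edges and blocks, and discover their supports.
\item If $v$ is not flagged, choose whether to start a new strand by flagging $v$.
\item If $v$ is flagged, flag and discover each neighbour joined to $v$ by an edge of $\omega$ that is not in the boundary of a recorded block.
\end{enumerate}
Suppose that $\omega\in\sA_\cC$. Record each edge and block of $\cC$, and start each of its strands, when it is first triggered by the vertex being processed. All edges of $\Pi$ at $v$ are known by step 3. So once a strand is started, exactly that strand is flagged before any other vertex is processed. This run lasts $N$ steps and determines $\cC$.

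Give weight $\eps$ to each recorded edge and each start of a strand, and weight $e^{-\eps|\partial X|}$ to each block $X$. By Lemma \ref{lem:count} with $a=0$, the options at each vertex have total weight at most $(1+\eps)^{\Delta+1}e^{(\Delta+1)/\lambda}\le e^{C\eps}$. The run for $\cC$ has weight at least
$\eps^{2|F|}\eps^{(\Delta+1)N/\lambda}e^{-\eps\Delta N}\ge\eps^{2|F|}e^{-C\eps N}$.
This proves \eqref{eq:entropy}.

\smallskip\noindent\emph{Energy.}
Put $k=R+1$. Define a product measure $\widetilde\bP$ by changing $\bP$ as follows. If the edge from a vertex of depth $1\le j\le k$ to its parent is closed in $\omega_1$, let it be closed in $\omega$ with probability $(1-\eta)e^{\beta^j}$ instead of $1-\eta$. The likelihood ratio $d\bP/d\widetilde\bP$ for this edge is $e^{-\beta^j}$ if it is closed, and is at most $\eta/(\eta-2\beta^j)\le e^{4\beta^j/\eta}$ if it is open.

Fix $\cC\in\sC_N$. Let $n_1$ be the number of strand vertices of depth at most $k$, and let $n_2$ be the number of edges of $\Pi$ with an endpoint outside $Z$. The event $\sA_\cC$ depends only on the edges touching strands. Parent edges are never in $\Pi$, so on $\sA_\cC$ every open parent edge touching a strand lies inside it. The open parent edges organise the $n_1$ vertices into trees, each with at most $\Delta^k$ vertices. Since strands avoid $L$, the root of each tree has some depth $j\ge1$, and its parent edge is closed. The parent edges of the tree contribute at most
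\[
-\beta^j+\frac4\eta\sum_{i\ge1}\Delta^i\beta^{j+i}\le-\frac{\beta^k}{2}
\]
to the log-likelihood ratio. The remaining edges touching strands contribute at most zero. Thus
\[
\bP(\sA_\cC)\le\exp[-\beta^{2k}n_1]\,\widetilde\bP(\sA_\cC).
\]

For each of the $n_2$ edges, $\gamma_e$ has at most $2k$ edges and all its vertices have depth at most $k$. Each such path meets at most $(2k+1)\Delta|B_k|\le\beta^{-2k}$ of these paths, including itself. We can therefore find at least $\beta^{2k}n_2$ disjoint ones, all but at most $n_1$ of which avoid the strands. The paths that do so are each open with probability at least $\beta^{2k}$, independently of each other and of $\sA_\cC$. It follows that
\begin{equation}\label{eq:energy}
\bP(\sA_\cC\cap\sB_\cC)\le\exp\bigl[-\beta^{2k}\max\{n_1,\beta^{2k}n_2\}\bigr]\,\widetilde\bP(\sA_\cC).
\end{equation}

\smallskip\noindent\emph{Conclusion.}
Let $x\le e^{-4}\eps^2$, and split $\Sigma_N$ into three parts.
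\begin{itemize}
\item If $1+2|F|>h^2N/2$ then $x^{|F|}\le\eps^{2|F|}e^{2-h^2N}$. By \eqref{eq:entropy}, these certificates contribute at most $e^{C\eps N+2-h^2N}$.
\item By \eqref{eq:entropy} and Proposition \ref{prop:vacant}, the certificates with $|S\setminus Z|\le h^2N$ contribute at most $C_R\,e^{C\eps N-h^2N}$ in expectation.
\item For the others, the bound $|S\setminus Z|\le1+2|F|+n_1+2n_2$ gives $\max\{n_1,n_2\}\ge h^2N/6$. The exponential factor in \eqref{eq:energy} is then at most $e^{-h^3N}$. Taking the $\widetilde\bP$-expectation of \eqref{eq:entropy} shows that they contribute at most $e^{C\eps N-h^3N}$ in expectation.
\end{itemize}
Since $\eps=h^4$, we obtain $\E\Sigma_N\le C_R\,e^{-h^3N/2}$. Fix $R$, and decrease $x$ so that $x\Delta(\lambda+2)\le h^3/4$. Then \eqref{eq:main} follows from \eqref{eq:reduction}.
\end{proof}

\section{Isoperimetry from cluster repulsion}\label{sec:iso}

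Let $X_1,\dots,X_k$ be disjoint finite sets such that each $X_i$, as well as their union, is connected in $G_p$. We call the family \textbf{$\delta$-weak} if each open edge of $\bigcup_i\partial X_i$ can be charged to one of the sets it touches in such a way that each $X_i$ is charged at most $\delta\kappa(X_i)$ times. The case $k=1$ of the next proposition is the anchored estimate of \cite{DLRSV}. What is new is that the constants do not depend on $k$.

\begin{prop}\label{prop:weak}
For each $p_c<p<1$ there exist positive constants $c$ and $C$ such that, for all $0<\delta\le c$ and $n\ge1$,
\[
\P_p\bigl(\text{some $\delta$-weak family has union $X$ with $o\in X\subseteq K_\infty$ and $\kappa(X)\ge n$}\bigr)\le Ce^{-c\max\{n,1/\delta\}}.
\]
\end{prop}

\begin{proof}
Take such a family with $o\in X_1$, and let $F_0$ be the set of open edges in $\bigcup_i\partial X_i$. Each $X_i$ is a cluster of $\omega\setminus F_0$, and so is a vertex of $\Gamma=\Gamma(\omega\setminus F_0,F_0)$. Let $F$ be the set of edges that lie on a simple path from $X_1$ to $\infty$ in $\Gamma$. It is non-empty because $o\in K_\infty$.

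Add to $\Gamma$ an auxiliary edge from $X_1$ to $\infty$. Together with $F$, it forms a maximal $2$-connected subgraph $\Gamma'$. By maximality, no path of edges of $F_0\setminus F$ joins two distinct vertices of $\Gamma'$. Reopening $F_0\setminus F$ therefore merges no two vertices of $\Gamma'$. So $F$ is admissible for $\omega\setminus F$, and each of its pieces contains exactly one vertex of $\Gamma'$.

Each edge of $F$ is charged to a set $X_i$ that is a vertex of $\Gamma'$, whence $1\le|F|\le\delta\kappa_F$. Moreover, each $X_i$ is joined to $X_1$ in $\Gamma$ by a path avoiding $\infty$. Following this path until it first meets $\Gamma'$ shows that $X_i$ lies in a piece, so $\kappa_F\ge\kappa(X)\ge n$. The probability in question is thus at most
\[
\E_p\sum_{F\text{ admissible}}(1-p)^{-|F|}\,\mathbf 1\bigl(|F|\le\delta\kappa_F,\ \kappa_F\ge\max\{n,1/\delta\}\bigr).
\]
Let $x$ be as in Proposition \ref{prop:main}. If $\delta\log\frac1{x(1-p)}\le x/2$ then each summand is at most $x^{|F|}e^{x\kappa_F}e^{-x\max\{n,1/\delta\}/2}$, and the claim follows from \eqref{eq:main}.
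\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $(n_k)_{k\ge0}$ take each positive integer value infinitely often, and put $U_0=K_\infty$. In round $k$, call a non-empty set $X\subseteq U_k$ a \emph{candidate} if it is connected in $G_p$, has at most $n_k$ vertices, and is joined to $U_k\setminus X$ by fewer than $\delta\kappa(X)$ open edges. Give the candidates independent uniform labels. Delete each candidate whose label is smaller than that of every other candidate meeting it, and let $U_{k+1}$ be what remains. The deleted sets are disjoint. Put $U=\bigcap_kU_k$. The law of $(G_p,U)$ is invariant by construction.

\medskip\noindent\textbf{Proof of (i).}
Suppose that a finite set $X\subseteq U$ is connected in $G_p$ and has fewer than $\delta\kappa(X)$ open edges to $U\setminus X$. Since $U_k\cap B_1(X)$ is eventually constant, $X$ is a candidate in all sufficiently late rounds with $n_k=|X|$. In each such round it is deleted with conditional probability bounded away from zero. As there are countably many finite sets, almost surely no such $X$ exists. For a general finite $W\subseteq U$, apply this to the components of $W$ in $G_p$ and use the subadditivity of $\kappa$.

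\medskip\noindent\textbf{Proof of (ii).}
Suppose that $\kappa(K')\ge n$. Since $\Phi$ is unbounded, $K'$ has a finite subset $K''\ni o$ that is connected in $G_p$ and has $\kappa(K'')\ge n$. Form a family from the deleted sets that meet $K''$. Whenever a member of the family is joined by an open edge to a set deleted in a strictly earlier round, add that set as well. This process terminates because each set has finitely many neighbours and the round numbers decrease.

Let $e$ be an open boundary edge of a member $X$ that was deleted in round $k$. If the other endpoint of $e$ is in $U_k$, charge $e$ to $X$. Otherwise that endpoint belongs to a member that was deleted earlier, and we charge $e$ to that member. Each member is charged only for edges that were counted against it when it was a candidate. The family is therefore $\delta$-weak, and its union contains $K''$. Proposition \ref{prop:weak} now gives (ii).
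\end{proof}

The construction uses extra randomness to order the deletions, and the order can affect the outcome. This suggests a final question.

\begin{question}
Can the set $U$ in Theorem \ref{thm:main} be taken to be an equivariant function of $G_p$ that is increasing in the set of open edges?
\end{question}

\end{document}
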